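\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\Lk}{\mathcal L_\epsilon}
\newcommand{\Er}{\mathcal E_\epsilon}
\newcommand{\Sq}{\mathcal S_\epsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\dm}{\,d\mathfrak m}
\newcommand{\lv}{\langle v\rangle}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[The overdamped limit in rough domains]{The exact order of the overdamped limit in rough domains, with a comparison theorem for kinetic and harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Kramers operator
\[
\eps^{-2}(\Delta_v-v\cdot\nabla_v)+\eps^{-1}v\cdot\nabla_x,\qquad (x,v)\in\Omega\times\R^n,
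\]
with an absorbing boundary, and its overdamped limit, the Dirichlet Laplacian in $\Omega$. The bounded domain $\Omega$ is only assumed to have a uniformly dense complement, or to be planar and simply connected. We prove that the error of the overdamped approximation, for exit times and for the exit rate, is bounded above and below by constant multiples of $\eps^{2-n}\sum_Q\mu(Q)^2$. Here $\mu$ is an average of harmonic measures and the sum runs over a grid of mesh $\eps$. For Ahlfors regular boundaries the approximation is therefore of first order precisely when the Poisson kernel is square integrable, as it is in Lipschitz domains. In the plane the order is determined by the integral means spectrum of the Riemann map. We also prove that in NTA domains the exit measure of the Langevin process is comparable to harmonic measure at all scales above a fixed multiple of $\eps$.
\end{abstract}
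\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded domain, let $\gamma$ be the standard Gaussian measure on $\R^n$, and put $d\mathfrak m=dx\,d\gamma(v)$. For $0<\eps\le1$ the Kramers operator
\[
\Lk:=\eps^{-2}(\Delta_v-v\cdot\nabla_v)+\eps^{-1}v\cdot\nabla_x
\]
generates the Langevin process
\[
dX_t=\eps^{-1}V_t\,dt,\qquad dV_t=-\eps^{-2}V_t\,dt+\sqrt2\,\eps^{-1}dW_t,
\]
where $W$ is a standard Brownian motion. The particle is absorbed at the time $\tau=\tau_\eps:=\inf\{t\ge0: X_t\notin\Omega\}$. The parameter $\eps$ is the mean free path. As $\eps\to0$ the position converges to the Brownian motion generated by $\Delta$. This is the overdamped, or Smoluchowski--Kramers, limit \cite{Kr,N}.

The effect of an absorbing boundary on this limit is an old question, going back to Wang and Uhlenbeck \cite{WU}. In one dimension, boundary layer analysis gives a correction of order $\eps$, which amounts to moving the boundary outwards by the Milne length \cite{MW,HDL}. In $C^2$ domains of any dimension, and in the presence of a force, Ramil \cite{R} proved that the quasi-stationary distribution of \cite{LRR} and its eigenvalue converge, and he left the speed of convergence open. For the related neutron transport equation, flat boundary layers are already delicate in a disk \cite{WG}, and an $L^2$ theory in non-convex $C^3$ domains is due to Guo and Wu \cite{GW}. All these quantitative arguments attach a half-space problem to each boundary point, and so they need a smooth boundary.

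This paper asks what the order of the approximation is when the boundary is not smooth, and for which domains it is still $\eps$. We call $\Omega$ \emph{thick} if one of the following conditions holds.
\begin{itemize}
\item[(T1)] There is $\theta>0$ such that $|B(\xi,r)\setminus\Omega|\ge\theta r^n$ for all $\xi\in\partial\Omega$ and $r>0$.
\item[(T2)] $n=2$ and $\Omega$ is simply connected.
\end{itemize}
Lipschitz domains and non-tangentially accessible (NTA) domains satisfy (T1). Our standing assumptions are
\begin{equation}\label{ass}
\begin{aligned}
(i)&\ \ \Omega\text{ is a bounded thick domain},\\
(ii)&\ \ f\in H^1(\R^n)\cap L^\infty(\R^n)\text{ is non-negative and has compact support},\\
(iii)&\ \ \Delta f\text{ is a finite measure, and $f|_\Omega$ is smooth and not identically zero}.
\end{aligned}
\end{equation}
The examples to have in mind are $f=1$ on $\Omega$, $f\in C_0^\infty(\Omega)$, and the first Dirichlet eigenfunction extended by zero. Let
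\[
u(x,v):=\E_{x,v}\int_0^\tau f(X_t)\,dt,\qquad -\Delta w=f\text{ in }\Omega,\quad w\in H^1_0(\Omega).
\]
Thus $u$ solves $-\Lk u=f$ with absorbing boundary, and $w$ is its overdamped approximation. Let $\omega^x$ be harmonic measure and set $\mu:=\int_\Omega f(x)\,\omega^x\,dx$. We introduce
\begin{equation}\label{ES}
\Er:=\int_{\Omega\times\R^n}f\,(u-w)\dm,\qquad \Sq:=\eps^{2-n}\sum_{Q}\mu(Q)^2,
\end{equation}
where $Q$ runs over the half-open cubes of the grid $\eps\mathbb Z^n$. If $f=1$ on $\Omega$, then $\Er/|\Omega|$ is the error in the mean exit time of a particle started from equilibrium.

The two main results, Theorem \ref{main} and Theorem \ref{comp}, are stated in Section \ref{sstat}. The first says that
\[
\Er\approx\Sq
\]
for small $\eps$, with constants depending only on $n$ and $\theta$. The second says that, in an NTA domain, the law of $X_\tau$ is comparable to harmonic measure down to the scale $\eps$. We state their consequences here. Define the exit rate
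\[
\lambda_\eps:=\sup\Big\{\lambda:\int_{\Omega\times\R^n}\E_{x,v}\,e^{\lambda\tau}\dm<\infty\Big\}.
\]
Let $\lambda_0$ and $\phi\ge0$ be the first Dirichlet eigenvalue and $L^2$-normalized eigenfunction of $-\Delta$.

\begin{theorem}\label{rate}
Let $\Omega$ be a bounded thick domain and take $f=\phi$. Then, for all small $\eps$,
\[
\lambda_0-\lambda_\eps\approx\lambda_0^2\,\Sq,
\]
with constants depending only on $n$ and $\theta$.
\end{theorem}

Let $\sigma:=\mathcal H^{n-1}|_{\partial\Omega}$. The boundary is Ahlfors regular if $\sigma(B(\xi,r))\approx r^{n-1}$ for $\xi\in\partial\Omega$ and $0<r<\operatorname{diam}\Omega$.

\begin{theorem}\label{first}
Assume \eqref{ass} and that $\partial\Omega$ is Ahlfors regular. If $d\mu=k\,d\sigma$ with $k\in L^2(\sigma)$, then $\Er\approx\eps\int k^2\,d\sigma$ for all small $\eps$. Otherwise $\Er/\eps\to\infty$. In particular, $\Er\approx\eps$ and $\lambda_0-\lambda_\eps\approx\eps$ in every bounded Lipschitz domain.
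\end{theorem}

For a conformal map $\Phi$ of the unit disk $\mathbb D$, the integral means spectrum is
\[
\beta_\Phi(t):=\limsup_{r\to1}\frac{\log\int_0^{2\pi}|\Phi'(re^{i\vartheta})|^t\,d\vartheta}{|\log(1-r)|}.
\]

\begin{theorem}\label{plane}
Let $\Phi$ map $\mathbb D$ conformally onto a bounded domain $\Omega$, and let $0\le f\in C_0^\infty(\Omega)$, $f\not\equiv0$. Then, for all small $\eps$,
\[
\Er\approx\big|\{z\in\mathbb D:(1-|z|)|\Phi'(z)|<\eps\}\big|,
\]
with constants depending on $\Phi$ and $f$. The order $s_*:=\sup\{s:\Er=O(\eps^s)\}$ is the unique root in $(0,1]$ of
\[
\beta_\Phi(-s)=1-s.
\]
It satisfies $s_*\ge1/(1+\beta_\Phi(-1))$, and $s_*=1$ if and only if $\beta_\Phi(-1)=0$.
\end{theorem}

There are bounded $\Phi$ with $\beta_\Phi(-1)>0$, see \cite[Chapter 8]{P}, so first order accuracy does fail for some planar domains. On the other hand, $\beta_\Phi(-1)\le0.403$ by \cite{HS}, so $s_*>0.71$ always. The bound $\beta_\Phi(-1)<1/4$ of the preprint \cite{O} improves this to $s_*>4/5$.

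Finally, define the kinetic exit measure by
\[
\mu_\eps(E):=\int_{\Omega\times\R^n}f(x)\,\Pb_{x,v}(X_\tau\in E)\dm .
\]
A chord-arc domain is an NTA domain with Ahlfors regular boundary. In such a domain, and for $f\in C_0^\infty(\Omega)$, we have $d\mu=k\,d\sigma$, and $k$ satisfies a reverse H\"older inequality with some exponent $q>1$ \cite{DJ,S}. In Lipschitz domains one can take $q=2$ \cite{D}.

\begin{theorem}\label{Lq}
Let $\Omega$ be a bounded chord-arc domain, let $0\le f\in C_0^\infty(\Omega)$, $f\not\equiv0$, and let $1<q<\infty$. Then $d\mu_\eps=k_\eps\,d\sigma$ for small $\eps$, and
\[
\limsup_{\eps\to0}\|k_\eps\|_{L^q(\sigma)}<\infty\quad\text{if and only if}\quad k\in L^q(\sigma).
\]
If $k$ satisfies the reverse H\"older inequality with exponent $q$, then so does $k_\eps$ on all surface balls of radius at least $C\eps$, with constants independent of $\eps$.
\end{theorem}

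The closest earlier result that we know of concerns an elliptic problem. For the Robin problem in one-sided NTA domains, David, Decio, Engelstein, Filoche, Mayboroda and Michetti \cite{DDE} compared Robin and Dirichlet harmonic measure. In pre-fractal domains they expressed the loss of total flux through the same sum of squares as in \eqref{ES}, and they noted the resemblance to kinetic boundary layers. The role of this sum for rough electrodes had been predicted by Halsey and Leibig \cite{HL}. The operator $\Lk$ is neither elliptic nor symmetric, and Theorem \ref{main} requires no quantitative connectivity of $\Omega$.

For Kolmogorov operators in domains whose boundary lies in the \emph{velocity} variable, Litsg{\aa}rd and Nystr\"om \cite{LN} compared the kinetic and elliptic boundary measures by treating an elliptic Green function as a solution of the kinetic equation. We use that device in the form $w(x+\eps v)$, the substitution $x+\eps v$ being due to Kramers \cite{Kr}. Here the boundary lies in the \emph{position} variable, and no kinetic boundary Harnack inequality is used.

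The upper bound for $\Er$ comes from testing the equation with a mollification of $w(x+\eps v)$. The lower bound comes from positivity: since $u\ge0$ and velocities are unbounded, $u$ cannot be close to a steep affine function of $v$ at points where it is small. We treat only the force-free equation, and we determine the order of the error, not a limiting constant.

Section \ref{sprel} fixes notation and Section \ref{sstat} contains the two main statements. Section \ref{sest} collects the elliptic and kinetic estimates. Theorem \ref{main} is proved in Section \ref{smain}, Theorem \ref{comp} in Section \ref{scomp}, and Theorem \ref{rate} in Section \ref{srate}. The remaining applications are derived in Section \ref{sapp}.

\section{Preliminaries}\label{sprel}

\subsection{Notation and conventions}
We write $z=(x,v)$, $Z_t=(X_t,V_t)$, $\lv=(1+|v|^2)^{1/2}$, $\check g(x,v)=g(x,-v)$, and throughout
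\[
y:=x+\eps v,\qquad Y_t:=X_t+\eps V_t.
\]
We let $\delta(x):=\operatorname{dist}(x,\partial\Omega)$, and $\xi_x$ is a Borel choice of nearest boundary point. Sets such as $\{\delta<r\}$ are subsets of $\Omega$. Integrals against $\mathfrak m$ are over $\Omega\times\R^n$. The functions $u$ and $w$ are extended by zero for $x\notin\Omega$.

In Sections \ref{sprel}--\ref{smain}, the constants $c$, $C$ and those in $\lesssim$ and $\approx$ depend only on $n$ and $\theta$. The constant $A$, the constants in $O(\cdot)$ and the meaning of ``small $\eps$'' may also depend on $\Omega$ and $f$. From Section \ref{scomp} on, all constants may depend on $\Omega$ and $f$. No constant depends on $\eps$.

\subsection{The Langevin process}
We have $Y_t=y+\sqrt2W_t$ and $\eps^2\dot X_t=Y_t-X_t$. Hence
\begin{equation}\label{avg}
X_t=e^{-t/\eps^2}x+\int_0^t\eps^{-2}e^{-(t-t')/\eps^2}Y_{t'}\,dt',
\end{equation}
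so $X_t$ is a convex combination of $x$ and the past values of $Y$. It is Gaussian with mean on the segment $[x,y]$. For $t\ge\eps^2$ its covariance is a multiple of the identity comparable to $t$. In particular
\begin{equation}\label{dens}
\Pb_z(X_t\in E)\lesssim t^{-n/2}|E|,\qquad t\ge\eps^2,
\end{equation}
and the Markov property gives $\sup_z\E_z\tau\le A$. The function $b(v):=e^{|v|^2/8}$ satisfies
\[
(\Delta_v-v\cdot\nabla_v)b=\Big(\frac n4-\frac{3|v|^2}{16}\Big)b\le C-b,
\]
so It\^o's formula yields
\begin{equation}\label{lyap}
\E_z\int_0^\tau b(V_t)\,dt\le A\,b(v).
\end{equation}
We let $\tau_0$ denote the exit time of the Brownian motion $Y$ from $\Omega$.

\subsection{Green operators and time reversal}
Let $P_tg(z):=\E_z[g(Z_t);\tau>t]$ and $G_\eps:=\int_0^\infty P_t\,dt$, so that $u=G_\eps f$. Let $G_0$ be the Green operator of $-\Delta$ in $\Omega$.

Start the process from $dx\,d\gamma$ on $\R^{2n}$. Then $V$ is a stationary, reversible and symmetric process, and $X_t$ has Lebesgue distribution given $V$. So $(X_{t-s},-V_{t-s})_{s\le t}$ has the same law as $(X_s,V_s)_{s\le t}$. The event $\{\tau>t\}$ is invariant under this reversal, and therefore
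\begin{equation}\label{rev}
\int g_1\,P_tg_2\dm=\int\check g_2\,P_t\check g_1\dm .
\end{equation}
Let $\Theta$ be smooth, with $\Theta$ and its derivatives of order at most two growing polynomially in $v$, uniformly for $x\in\overline\Omega$. By \eqref{lyap} we have Dynkin's formula $\E_z\Theta(Z_\tau)=\Theta(z)+G_\eps\Lk\Theta(z)$. With \eqref{rev} this gives
\begin{equation}\label{dyn}
\int f\,\big(\E_z\Theta(Z_\tau)-\Theta\big)\dm=\int\check u\,\Lk\Theta\dm .
\end{equation}
If $g$ is smooth and bounded in $\Omega\times\R^n$, the same two facts show that $U=G_\eps g$ solves $-\Lk U=g$ in the sense of distributions. By H\"ormander's theorem \cite{H}, $U$ agrees almost everywhere with a smooth function. It agrees with it everywhere, because $U=P_tU+O(t)$ and $Z_t$ has a density.

\subsection{Harmonic measure}
For $\xi\in\partial\Omega$ and $r>0$ there is a probability measure $\nu$ on $B(\xi,r)\setminus\Omega$ with
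\begin{equation}\label{frost}
\nu(B(x,s))\lesssim(s/r)^{n-1}\qquad\text{for all }x\text{ and }s.
\end{equation}
Under (T1), take normalized Lebesgue measure. Under (T2), the complement is connected and unbounded, so it meets every circle $|x-\xi|=s$, and we lift the measure $ds/r$ on $(0,r)$. By Wiener's criterion $w$ is continuous in $\R^n$. Moreover,
\begin{equation}\label{riesz}
\Delta w=\mu-f1_\Omega\quad\text{in }\R^n.
\end{equation}
We will also use the following consequence of the formula for spherical means. If $g\in L^1(\R^n)$, $\Delta g$ is a finite measure, and $\varrho$ is a radial probability density with second moment at most $C\eps^2$, then
\begin{equation}\label{moll}
\|g*\varrho-g\|_{L^1}\lesssim\eps^2|\Delta g|(\R^n).
\end{equation}

\section{Statements of the main theorems}\label{sstat}

The first theorem identifies the order of the error. It also applies pathwise, when the Langevin particle and its Brownian approximation $Y$ are driven by the same noise.

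\begin{theorem}\label{main}
Assume \eqref{ass}. There are $C=C(n,\theta)$ and $\eps_0=\eps_0(\Omega,f)>0$ such that
\[
C^{-1}\Sq\le\Er\le C\Sq\qquad\text{for }0<\eps<\eps_0.
\]
If $f=1$ on $\Omega$, then also
\[
C^{-1}\Sq\le\int\E_z|\tau_\eps-\tau_0|\dm\le C\Sq .
\]
In case (T2) the constant $C$ is absolute.
\end{theorem}

\begin{remark}
Some thickness is needed. Remove from a ball a compact set $E$ of positive capacity with $\mathcal H^{n-1}(E)=0$. The paths of $X$ are $C^1$, so almost no translate of a given path meets $E$. Hence $u$ is unchanged almost everywhere, while $w$ decreases, and $\Er$ does not tend to zero.
\end{remark}

The second theorem compares the exit measures. We use NTA domains as defined in \cite{JK}, so fractal boundaries are allowed. If $f\in C_0^\infty(\Omega)$, then $\mu$ is comparable to harmonic measure with any fixed pole, by Harnack's inequality.

\begin{theorem}\label{comp}
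Let $\Omega$ be a bounded NTA domain and let $0\le f\in C_0^\infty(\Omega)$, $f\not\equiv0$. There are $C$ and $\eps_0>0$, depending on $\Omega$ and $f$, such that for $0<\eps<\eps_0$ and $\xi\in\partial\Omega$,
\begin{align}
C^{-1}\mu(B(\xi,r))&\le\mu_\eps(B(\xi,r))\le C\mu(B(\xi,r)),&&r\ge C\eps,\label{large}\\
\mu_\eps(B(\xi,r))&\le C(r/\eps)^{n-1}\mu(B(\xi,\eps)),&&r\le\eps.\label{small}
\end{align}
\end{theorem}

\section{Boundary estimates and energy estimates}\label{sest}

We assume \eqref{ass} throughout this section.

\subsection{The elliptic energy in a boundary layer}
Let $I(r):=\int_{\{\delta<r\}}|\nabla w|^2dx$.

\begin{lemma}\label{ell}
We have $\Sq/\eps^2\to\infty$ as $\eps\to0$. For small $\eps$ and all $R\ge1$,
\[
\Sq\lesssim I(2\sqrt n\,\eps),\qquad I(R\eps)\lesssim R^2\Sq .
\]
\end{lemma}

\begin{proof}
Suppose that $\eps^{-n}\sum\mu(Q)^2$ is bounded along a sequence $\eps\to0$. Then $\mu\in L^2(\R^n)$, and $w\in H^2(\R^n)$ by \eqref{riesz}. Hence $\Delta w=0$ almost everywhere on $\{w=0\}$, which forces $\mu=0$. This contradicts $\mu(\R^n)=\int_\Omega f>0$. The first claim follows, and it suffices to prove the other two up to errors $A\eps^2$ and $AR^2\eps^2$.

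Testing \eqref{riesz} with a cutoff function for $Q$ supported in $2Q$ gives
\[
\mu(Q)^2\lesssim\eps^{n-2}\int_{2Q}|\nabla w|^2+\eps^n\int_{2Q}f^2.
\]
Summing over the cubes that meet $\partial\Omega$ gives $\Sq\lesssim I(2\sqrt n\eps)+A\eps^2$.

For the last estimate fix $\xi\in\partial\Omega$, and put $B=B(\xi,r)$ and $a=\|f\|_\infty$. The function $w^\sharp=w+a|x-\xi|^2/(2n)$ is non-negative and subharmonic in $\R^n$, with Riesz measure $\mu^\sharp\le\mu+a\,dx$. In $2B$ write $w^\sharp=H-G_{2B}\mu^\sharp$, where $H\ge w^\sharp$ is harmonic and $G_{2B}$ is the Green operator of $2B$. The measure $\nu$ in \eqref{frost} satisfies $G_{2B}\nu\lesssim r^{2-n}$, and $w=0$ on its support. By Harnack's inequality,
\[
\sup_Bw^\sharp\lesssim\int H\,d\nu=\int w^\sharp d\nu+\int G_{2B}\nu\,d\mu^\sharp\lesssim ar^2+r^{2-n}\mu(2B).
\]
Caccioppoli's inequality for $w^\sharp$ now gives
\[
\int_B|\nabla w|^2\lesssim r^{2-n}\mu(4B)^2+a^2r^{n+2}.
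\]
Let $r=R\eps\le\operatorname{diam}\Omega$. Cover $\{\delta<r\}$ by balls $B(\xi_j,2r)$, where the points $\xi_j\in\partial\Omega$ are $r$-separated. Each ball $B(\xi_j,8r)$ meets at most $CR^n$ grid cubes, and each cube meets boundedly many of these balls. By the Cauchy--Schwarz inequality,
\[
I(r)\lesssim r^{2-n}R^n\sum_Q\mu(Q)^2+Ar^2=R^2(\Sq+A\eps^2).
\]
For $r\ge\operatorname{diam}\Omega$ the function $I$ is constant.
\end{proof}

\subsection{Absorption near the boundary}

\begin{lemma}\label{hit}
There is $\kappa=\kappa(n,\theta)\in(0,1]$ with the following property. If $\xi\in\partial\Omega$, $s\ge\eps$ and $x,y\in\overline B(\xi,s)$, then
\[
\Pb_z(\tau\le s^2)\ge c,\qquad \Pb_z(\tau>t)\lesssim(s/\sqrt t)^{\kappa}\quad\text{for all }t>0.
\]
\end{lemma}

\begin{proof}
For the first bound we may rescale so that $\xi=0$, $s=1$ and $\eps\le1$. Under (T1), the density of $X_1$ is bounded below on $B(0,1)$, so $\Pb_z(X_1\notin\Omega)\ge c$.

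Under (T2), fix a smooth curve on $[1/2,1]$ which winds around the origin and crosses itself transversally. There is $\eta>0$ such that every curve uniformly within $\eta$ of it separates $0$ from $\infty$, and hence meets $\R^2\setminus\Omega$. Extend the fixed curve to a curve $\Gamma$ on $[0,1]$ with $\Gamma(0)=x$ and $\|\Gamma\|_{C^2}\le C$, and put $\Upsilon=\Gamma+\eps^2\Gamma'$. By \eqref{avg},
\[
X_t-\Gamma(t)=\int_0^t\eps^{-2}e^{-(t-t')/\eps^2}\big(Y_{t'}-\Upsilon(t')\big)\,dt'.
\]
The kernel is bounded by an absolute constant when $t-t'\ge1/4$. Consider the event that $|Y-\Upsilon|\le C$ on $[0,t_1]$ and $|Y-\Upsilon|\le\eta/2$ on $[t_1,1]$. If $t_1$ is a small constant, then on this event $|X-\Gamma|\le\eta$ on $[1/2,1]$, so $\tau\le1$. The paths $\Upsilon$ are uniformly Lipschitz, so the event has probability at least $c$ by the Cameron--Martin theorem.

For the second bound, let $T(R)$ be the first time that $|Y-\xi|\ge R$, where $R\ge s$. By \eqref{avg}, $X$ stays in $\overline B(\xi,R)$ up to time $T(R)$. For a large constant $L$ we have $\Pb_z(T(Ls)\le s^2)\le c/2$, and so $\Pb_z(\tau<T(Ls))\ge c/2$. Iterating at the times $T(L^js)$, we obtain $\Pb_z(\tau>T(R))\lesssim(s/R)^{\kappa'}$ for some $\kappa'>0$. Also
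\[
\Pb_z(T(R)\ge t)\le\Pb_z(|Y_t-\xi|\le R)\lesssim(R/\sqrt t)^n.
\]
For $\sqrt t\ge s$, choose $R^2=s\sqrt t$ and add the two estimates.
\end{proof}

\subsection{The kinetic energy}
The next lemma is the usual dissipation identity of kinetic theory, in a form which needs no trace on $\partial\Omega$. Put $p_t(x,v):=\Pb_{x,-v}(\tau\le t)$.

\begin{lemma}\label{en}
Let $g$ be smooth and bounded in $\Omega\times\R^n$. Put $U=G_\eps g$ and $F=\eps^{-1}\nabla_vU$. Then
\begin{equation}\label{B}
\mathcal B:=\int gU\dm-\int|F|^2\dm\ge0.
\end{equation}
If $g\ge0$, then for all $t>0$
\begin{equation}\label{hardy}
\int U^2p_t\dm\le2t\Big(\mathcal B+\int|F|^2p_t\dm\Big).
\end{equation}
If $g$ depends only on $x$, then
\begin{equation}\label{pyth}
\int g\,(U-G_0g)\dm=\mathcal B+\int|F-\nabla G_0g|^2\dm .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau_j\uparrow\tau$ be the exit times of $Z$ from a compact exhaustion of $\Omega\times\R^n$. The function $U$ is bounded, and $\E_z|U(Z_{\tau_j})|\le\|g\|_\infty\E_z(\tau-\tau_j)\to0$. Apply It\^o's formula to $U^2$ up to time $t\wedge\tau_j$ and let $j\to\infty$. This gives
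\[
U^2-P_t(U^2)+2\int_0^tP_s(|F|^2)\,ds=2\int_0^tP_s(gU)\,ds.
\]
By \eqref{rev}, $\int P_sg_1\dm=\int g_1(1-p_s)\dm$ for every $g_1$ that is non-negative or bounded. Hence
\[
\int U^2p_t\dm+2\int_0^t\!\!\int|F|^2(1-p_s)\dm\,ds=2\int_0^t\!\!\int gU(1-p_s)\dm\,ds.
\]
Since $p_s\downarrow0$ as $s\downarrow0$, dividing by $2t$ and letting $t\to0$ proves \eqref{B}. The same identity can now be written as
\[
\int U^2p_t\dm=2t\mathcal B+2\int_0^t\!\!\int(|F|^2-gU)p_s\dm\,ds,
\]
which gives \eqref{hardy}.

Let $g=g(x)$ and $\zeta\in C_0^\infty(\Omega)$. Dynkin's formula, \eqref{rev} and Gaussian integration by parts give
\[
\int_\Omega g\zeta\,dx=\eps^{-1}\int U\,v\cdot\nabla\zeta\dm=\int F\cdot\nabla\zeta\dm .
\]
By density we may take $\zeta=G_0g$. Then $\int F\cdot\nabla G_0g\dm=\int gG_0g=\int|\nabla G_0g|^2$, and \eqref{pyth} follows by expanding the square.
\end{proof}

From now on $F=\eps^{-1}\nabla_vu$. By Lemma \ref{en},
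\begin{equation}\label{Eid}
\Er=\mathcal B+\int|F-\nabla w|^2\dm,\qquad\mathcal B\ge0,\qquad\int|F|^2\dm\le A.
\end{equation}

\begin{lemma}\label{layer}
For small $\eps$ and all $R\ge1$,
\[
\int_{\{\delta(x)\le R\eps,\ |v|\le R\}}u^2\dm\lesssim R^4\eps^2(\Er+\Sq).
\]
\end{lemma}

\begin{proof}
Let $s=2R\eps$. By Lemma \ref{hit}, $p_{s^2}\ge c$ on the domain of integration. By \eqref{hardy} and \eqref{Eid}, the integral is at most
\[
Cs^2\Big(\Er+\int|\nabla w|^2p_{s^2}\dm\Big).
\]
By \eqref{avg}, $|X_t-x|\le\eps|v|+\sqrt2\sup_{t'\le t}|W_{t'}|$. Hence $\int p_{s^2}(x,v)\,d\gamma(v)\lesssim e^{-c\delta(x)^2/s^2}$, and Lemma \ref{ell} gives
\[
\int|\nabla w|^2p_{s^2}\dm\lesssim\sum_{j\ge1}e^{-c(j-1)^2}I(js)\lesssim R^2\Sq .\qedhere
\]
\end{proof}

\section{The order of the error: Theorem \ref{main}}\label{smain}

\subsection{The upper bound}
Let $\varrho_\eps$ be a standard radial mollifier supported in $B(0,\eps)$, and let $\gamma_\eps$ be the density of $\eps v$. Put
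\[
\tilde w:=w*\varrho_\eps\ge0,\qquad g:=(\mu+f1_{\R^n\setminus\Omega})*\varrho_\eps .
\]
Then $\Delta\tilde w=g-f*\varrho_\eps$ by \eqref{riesz}. Since $\Lk[\tilde w(y)]=(\Delta\tilde w)(y)$, formula \eqref{dyn} gives
\begin{equation}\label{test}
\int f\,\E_z\tilde w(Y_\tau)\dm+\int\check u\,(f*\varrho_\eps)(y)\dm=\int f\,\tilde w(y)\dm+\int\check u\,g(y)\dm .
\end{equation}
By \eqref{moll}, the first term on the right equals
\[
\int_\Omega f\,(w*\varrho_\eps*\gamma_\eps)\,dx=\int_\Omega fw\,dx+O(\eps^2).
\]
For the second term on the left, let $\bar u=\int u\,d\gamma$. The Gaussian Poincar\'e inequality and \eqref{Eid} give $\|\check u-\bar u\|_{L^2(\mathfrak m)}\le A\eps$. Also $\|(f*\varrho_\eps)(y)-f(x)\|_{L^2(\mathfrak m)}\lesssim\eps\|\nabla f\|_2$. Splitting $\check u=\bar u+(\check u-\bar u)$ and using \eqref{moll}, we obtain
\[
\Big|\int\check u\,\big[(f*\varrho_\eps)(y)-f(x)\big]\dm\Big|\le\|u\|_\infty\|f*\varrho_\eps*\gamma_\eps-f\|_{L^1}+A\eps^2=O(\eps^2).
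\]

It remains to estimate the last term in \eqref{test}. We have $\eps^2\|g\|_2^2\lesssim\Sq+A\eps^2\lesssim\Sq$. If $x\in\Omega$ and $g(y)\ne0$, then $\delta(x)\le\eps(1+|v|)$. Moreover, for $j\ge1$,
\[
\int_{\{|v|\ge j-1\}}g(y)^2\dm\le\|g\|_2^2\,\gamma(\{|v|\ge j-1\}).
\]
Decompose into the shells $j-1\le|v|<j$, and apply Lemma \ref{layer} with $R=j+1$. This gives
\[
\int\check u\,g(y)\dm\lesssim\sum_{j\ge1}j^2e^{-cj^2}(\Er+\Sq)^{1/2}\Sq^{1/2}\lesssim(\Er+\Sq)^{1/2}\Sq^{1/2}.
\]
Insert these estimates in \eqref{test}. By Young's inequality and $\eps^2=o(\Sq)$ we conclude that
\begin{equation}\label{upper}
\Er+\int f\,\E_z\tilde w(Y_\tau)\dm\lesssim\Sq .
\end{equation}
Both terms on the left are non-negative, so the upper bound is proved.

\subsection{The lower bound}
Fix $x\in\Omega$ and put
\[
p=\eps\nabla w(x),\qquad e(x)=\eps\|F(x,\cdot)-\nabla w(x)\|_{L^2(\gamma)}.
\]
For almost every $x$, the Gaussian Poincar\'e inequality gives
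\[
0\le u(x,v)=\bar u(x)+p\cdot v+\mathcal R(v),\qquad\|\mathcal R\|_{L^2(\gamma)}\le e(x).
\]
Let $L\ge1$. If $p\neq0$, the half-space $\{p\cdot v\le-L|p|\}$ has a positive Gaussian measure depending only on $L$. Averaging over it gives $L|p|\le\bar u(x)+C_Le(x)$. Averaging instead over the unit ball, where $p\cdot v$ has mean zero, gives
\[
\bar u(x)\lesssim\Big(\int_{|v|\le1}u(x,v)^2d\gamma\Big)^{1/2}+e(x).
\]
Combine the two inequalities, square, and integrate over $\{\delta<2\sqrt n\eps\}$. By \eqref{Eid} and Lemma \ref{layer},
\[
L^2I(2\sqrt n\eps)\le C(\Er+\Sq)+C_L\Er,
\]
where $C$ does not depend on $L$. By Lemma \ref{ell} the left-hand side is at least $cL^2\Sq$. Choosing $L=L(n,\theta)$ large gives $\Sq\lesssim\Er$.

\subsection{The pathwise estimate}
Let $f=1$ on $\Omega$. Then $\E_z\tau=u(z)$ and $\E_z\tau_0=w(y)$, so \eqref{moll} gives
\[
\int\E_z(\tau-\tau_0)\dm=\Er+O(\eps^2).
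\]
This implies the lower bound. Since $w+|x|^2/(2n)$ is subharmonic, $w\le\tilde w+\eps^2$. By the strong Markov property,
\[
\E_z(\tau_0-\tau)_+\le\E_zw(Y_\tau)\le\E_z\tilde w(Y_\tau)+\eps^2.
\]
The upper bound now follows from \eqref{upper} and the identity $|\tau-\tau_0|=(\tau-\tau_0)+2(\tau_0-\tau)_+$. This proves Theorem \ref{main}.

\section{Comparison of the exit measures: Theorem \ref{comp}}\label{scomp}

In this section $\Omega$ is a bounded NTA domain of diameter $D$, and $0\le f\in C_0^\infty(\Omega)$, $f\not\equiv0$. Put
\[
h(\xi,s):=s^{2-n}\mu(B(\xi,s)).
\]
The function $w$ is positive in $\Omega$, and near $\partial\Omega$ it is harmonic and comparable to a Green function. We use the following results of Jerison and Kenig \cite{JK}. There is $\beta\in(0,1]$ such that, for $\xi\in\partial\Omega$, $0<s\le R\le10D$ and $y\in\Omega$,
\begin{gather}
(s/R)^Ch(\xi,R)\lesssim h(\xi,s)\lesssim(s/R)^\beta h(\xi,R),\label{doub}\\
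\sup_{B(\xi,s)}w\approx h(\xi,s),\qquad w(y)\approx h(\xi_y,\delta(y)).\label{cfms}
\end{gather}
In addition, if $0\le H\le1$ is harmonic in $\Omega\cap B(\xi,R)$ and vanishes continuously on $\partial\Omega\cap B(\xi,R)$, then
\begin{equation}\label{bhp}
H\lesssim w/h(\xi,R)\quad\text{in }\Omega\cap B(\xi,R/2).
\end{equation}
These statements combine the doubling property, the Carleson and H\"older estimates, the comparison of harmonic measure with the Green function, and the boundary Harnack principle. They extend from small scales to the stated range because the constants may depend on $\Omega$ and $f$.

\subsection{An elliptic weight}
Fix $0<r\le D$ and define, for $y\in\R^n$,
\[
\psi(y):=r^{2-n}\int\exp\Big(-\Big\langle\frac{y-\xi'}r\Big\rangle\Big)\,d\mu(\xi').
\]
Then
\begin{equation}\label{psi1}
|\nabla\psi|\le\psi/r,\qquad|\Delta\psi|\lesssim\psi/r^2,\qquad\psi(y')\le e^{|y-y'|/r}\psi(y).
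\end{equation}
For $\xi'\in\partial\Omega$ we have $|y-\xi'|\ge\delta(y)/2+|\xi_y-\xi'|/4$. So \eqref{doub} gives
\begin{equation}\label{psi2}
\psi(\xi)\approx h(\xi,r)\quad(\xi\in\partial\Omega),\qquad\psi(y)\lesssim e^{-\delta(y)/(2r)}h(\xi_y,r).
\end{equation}
By \eqref{doub} and \eqref{cfms}, $w(y)\lesssim(\delta(y)/r)^\beta e^{\delta(y)/r}h(\xi_y,r)$, and hence
\begin{equation}\label{psi3}
w(y)\lesssim(\delta(y)/r)^\beta e^{2\delta(y)/r}\psi(y).
\end{equation}

\begin{lemma}\label{pot}
We have $r^{-2}G_0\psi\lesssim w+\psi$ in $\Omega$, uniformly in $r$.
\end{lemma}

\begin{proof}
Let $s\le D$. From any point of $\{\delta\le s\}$, Brownian motion leaves $\Omega$ within time $s^2$ with probability at least $c$. Hence $G_01_{\{\delta\le s\}}\lesssim s^2$. Put $g_s(y):=h(\xi_y,s)1_{\{\delta\le s\}}(y)$. We claim that
\begin{equation}\label{claim}
G_0g_s(y)\lesssim s^2h(\xi_y,\max\{s,\delta(y)\}).
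\end{equation}
Write $\xi=\xi_y$, $\rho=\max\{s,\delta(y)\}$ and $R_j=2^{j+1}\rho$. On $B(\xi,4\rho)$ we have $g_s\lesssim h(\xi,\rho)$, so this ball contributes at most $Cs^2h(\xi,\rho)$.

For $j\ge1$ let $E_j=\{\delta\le s\}\cap B(\xi,2R_j)\setminus B(\xi,R_j)$, which is empty unless $R_j\le D$. By \eqref{doub}, $g_s\lesssim2^{-j\beta}h(\xi,R_j)$ on $E_j$. The function $G_01_{E_j}$ is at most $Cs^2$ and is harmonic in $\Omega\cap B(\xi,R_j)$. So \eqref{bhp} gives $G_01_{E_j}(y)\lesssim s^2w(y)/h(\xi,R_j)$. The sets $E_j$ therefore contribute at most
\[
Cs^2w(y)\sum_j2^{-j\beta}\lesssim s^2h(\xi,\rho),
\]
which proves \eqref{claim}.

By \eqref{psi2} and \eqref{doub}, $\psi\lesssim\sum_ie^{-2^i/4}g_{2^ir}$ in $\Omega$, where the sum is over $i\ge0$ with $2^ir\le D$. Then \eqref{claim} and \eqref{doub} give
\[
r^{-2}G_0\psi(y)\lesssim h(\xi_y,\max\{r,\delta(y)\}).
\]
The right-hand side is at most $C\psi(y)$ if $\delta(y)\le r$, and at most $Cw(y)$ otherwise.
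\end{proof}

\subsection{A pointwise comparison}

\begin{lemma}\label{point}
There are $\alpha\in(0,1/2]$ and $K_0\ge1$ such that, for small $\eps$, $K_0\eps\le r\le D$ and $\xi\in\partial\Omega$,
\[
|u(x,v)-w(x+\eps v)|\lesssim(\eps/r)^\alpha h(\xi,r)\,e^{|v|^2/4},\qquad x\in B(\xi,2r),\ v\in\R^n.
\]
\end{lemma}

\begin{proof}
Let $K=r/\eps$. We first treat $U(z):=\E_z\int_0^\tau f(Y_t)\,dt$ in place of $u$. Define
\[
\Psi(z):=\psi(y)\big(1+K^{-2}b(v)\big),\qquad N(z):=w(y)+\Psi(z),\qquad M:=\sup_{\Omega\times\R^n}U/N.
\]
Then $M<\infty$, because $U$ is bounded and $\Psi$ is bounded below on $\Omega\times\R^n$ by \eqref{psi1}. For $0<a\le1$ we have
\begin{equation}\label{elem}
\big(\lv/K\big)^ae^{2|v|/K}\big(1+K^{-2}e^{|v|^2/16}\big)\lesssim K^{-a/2}\big(1+K^{-2}b(v)\big).
\end{equation}
This is immediate if $|v|^2\le K$. If $|v|^2>K$, it follows from $K^2\le|v|^4$ and the growth of $b$.

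\emph{Step 1.} Let $\alpha=\min\{\kappa/8,\beta/2\}$. We show that
\begin{equation}\label{bd}
|U(z)-w(y)|\lesssim(1+M)K^{-\alpha}\Psi(z)\quad\text{if }x\notin\Omega\text{ or }y\notin\Omega.
\end{equation}
If $x\notin\Omega$, then $U(z)=0$, and either $w(y)=0$ or $\delta(y)\le\eps|v|$. So \eqref{bd} follows from \eqref{psi3} and \eqref{elem}.

Suppose that $x\in\Omega$ and $y\notin\Omega$, so that $w(y)=0$. The segment $[x,y]$ contains a boundary point, and Lemma \ref{hit} gives $\Pb_z(\tau>t)\lesssim(\eps\lv/\sqrt t)^\kappa$. By \eqref{psi1} and \eqref{psi3}, $(w+\psi)(Y_t)\lesssim e^{4|Y_t-y|/r}\psi(y)$. Therefore
\[
\|(w+\psi)(Y_t)\|_{L^4(\Pb_z)}\lesssim\psi(y),\qquad t\le r^2.
\]
The variable $V_{r^2}$ is Gaussian with mean $e^{-K^2}v$ and covariance at most the identity, so $\|b(V_{r^2})\|_{L^2(\Pb_z)}\lesssim e^{|v|^2/16}$. Now
\[
U(z)=\E_z[U(Z_{r^2});\tau>r^2]+\int_0^{r^2}\E_z[f(Y_t);\tau>t]\,dt .
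\]
Use $U\le M(w+\psi)(y)(1+K^{-2}b(v))$ in the first term and $f\lesssim w$ in the second. H\"older's inequality with exponents $4,2,4$ gives
\[
U(z)\lesssim(1+M)\,\psi(y)\big(\lv/K\big)^{\kappa/4}\big(1+K^{-2}e^{|v|^2/16}\big),
\]
and \eqref{bd} follows from \eqref{elem}.

\emph{Step 2.} Let $x,y\in\Omega$ and $T=\min\{\tau,\tau_0\}$. The functions $U(z)$ and $w(y)$ have the same source $f(Y_t)$ up to time $T$. Hence
\[
U(z)-w(y)=\E_z[U(Z_T)-w(Y_T)],
\]
and \eqref{bd} applies at the point $Z_T$. A computation using \eqref{psi1} gives
\[
\Lk\Psi=\Delta\psi+r^{-2}b(v)\Big[\Big(\frac n4-\frac{3|v|^2}{16}\Big)\psi+\frac\eps2\,v\cdot\nabla\psi+\eps^2\Delta\psi\Big]\le Cr^{-2}\psi,
\]
where $\psi$ and its derivatives are evaluated at $y$. By It\^o's formula, Fatou's lemma and Lemma \ref{pot},
\[
\E_z\Psi(Z_T)\le\Psi(z)+Cr^{-2}G_0\psi(y)\lesssim N(z).
\]
Together with \eqref{bd}, this shows that
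\[
|U(z)-w(y)|\le C(1+M)K^{-\alpha}N(z)\quad\text{for all }z.
\]
In particular $M\le1+C(1+M)K^{-\alpha}$, so $M\le3$ if $K\ge K_0$ and $K_0$ is large. For $x\in B(\xi,2r)$, the bounds \eqref{psi1}--\eqref{psi3} give $N(z)\lesssim h(\xi,r)e^{|v|^2/4}$. This proves the lemma with $U$ in place of $u$, and also shows that $U(z)\lesssim h(\xi,r)e^{|v|^2/4}$.

\emph{Step 3.} Choose $0\le f_1\in C_0^\infty(\Omega)$ equal to $1$ near $\supp f$. For small $\eps$,
\[
|f(x)-f(y)|\lesssim\eps^{1/2}f_1(y)+1_{\{|v|>\eps^{-1/2}\}}\le\eps^{1/2}f_1(y)+e^{-1/(8\eps)}b(v).
\]
Steps 1 and 2 apply to $f_1$, after enlarging $K_0$, and the corresponding measure is comparable to $\mu$. Using also \eqref{lyap}, we get for $x\in B(\xi,2r)$
\[
|u(z)-U(z)|\lesssim\eps^{1/2}h(\xi,r)e^{|v|^2/4}+e^{-1/(8\eps)}b(v).
\]
Since $h(\xi,r)\gtrsim\eps^C$ by \eqref{doub}, and $\eps\lesssim\eps/r$, the lemma follows.
\end{proof}

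\subsection{Proof of Theorem \ref{comp}}
Let $r_0=\operatorname{dist}(\supp f,\partial\Omega)/2$. If $\Theta$ is supported in $B(\xi,r_0)\times\R^n$, then \eqref{dyn} reads
\begin{equation}\label{dyn2}
\int f\,\E_z\Theta(Z_\tau)\dm=\int\check u\,\Lk\Theta\dm .
\end{equation}
Let $0\le\zeta_s\le1$ be a standard cutoff function, equal to $1$ on $B(\xi,s)$ and supported in $B(\xi,2s)$. Lemma \ref{point} with $r=K_0\eps$, together with \eqref{doub} and \eqref{cfms}, gives
\[
u(x,v)\lesssim h(\xi,\eps)e^{|v|^2/4},\qquad x\in B(\xi,2\eps).
\]
For $s\le\eps$, take $\Theta=\zeta_s(x)$ in \eqref{dyn2}. We obtain $\mu_\eps(B(\xi,s))\lesssim\eps^{-1}s^{n-1}h(\xi,\eps)$, which is \eqref{small}.

Next take $\Theta=\zeta_\eps(x)\lv^2$, for which $|\Lk\Theta|\lesssim\eps^{-2}\lv^3$. This proves the estimate
\begin{equation}\label{mom}
\int f\,\E_z\big[\langle V_\tau\rangle^2;\,X_\tau\in B(\xi,r)\big]\dm\lesssim\mu(B(\xi,r))
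\end{equation}
for $r=\eps$. By covering and doubling it holds for all $r\ge\eps$. This contains the upper bound in \eqref{large}.

For the lower bound let $K_0\eps\le r\le r_0$, $\zeta=\zeta_{r/2}$ and $\Theta=\zeta+\eps v\cdot\nabla\zeta$. Then $\Lk\Theta=\nabla^2\zeta(v,v)$, which is even in $v$. Write $B=B(\xi,r)$. By \eqref{dyn2}, \eqref{mom} and Lemma \ref{point},
\[
\int\zeta\,d\mu_\eps=\iint_{\R^{2n}}w(x+\eps v)\,\nabla^2\zeta(x)(v,v)\,dx\,d\gamma+O\big((\eps/r)^\alpha\mu(B)\big).
\]
Change variables to $y$ in the double integral. The difference $\nabla^2\zeta(y-\eps v)-\nabla^2\zeta(y)$ is $O(\eps|v|r^{-3})$. It is supported in $B(\xi,2r\lv)$, where $w\lesssim\lv^Ch(\xi,r)$. So the double integral equals $\int w\Delta\zeta\,dy+O((\eps/r)\mu(B))$, and $\int w\Delta\zeta\,dy=\int\zeta\,d\mu$ by \eqref{riesz}. Consequently
\[
\mu_\eps(B)\ge\mu(B(\xi,r/2))-C(\eps/r)^\alpha\mu(B).
\]
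By doubling, this proves the lower bound when $r/\eps$ is large and $r\le r_0$. For $r>r_0$ it follows by monotonicity. This proves Theorem \ref{comp}.

\section{The exit rate: Theorem \ref{rate}}\label{srate}

We work in $L^2(\mathfrak m)$. Let $\Pi g=\int g\,d\gamma$ and $Jg=\check g$. By \eqref{rev}, $G_\eps^*=JG_\eps J$. Since $G_\eps1\le C$, Schur's test gives $\|G_\eps\|\le C$. By \eqref{B}, the Gaussian Poincar\'e inequality and duality,
\begin{equation}\label{off}
\|(1-\Pi)G_\eps\|+\|G_\eps(1-\Pi)\|\lesssim\eps .
\end{equation}
Put $T:=G_\eps-G_0\Pi$ and $T_0:=\Pi T\Pi$. The operator $T_0$ on $L^2(\Omega)$ is self-adjoint, and it is non-negative by \eqref{pyth}. Hence
\begin{equation}\label{psd}
\|T_0g\|^2\le\|T_0\|\,\langle g,T_0g\rangle .
\end{equation}

\begin{lemma}\label{norm}
We have $\|T\|\to0$ as $\eps\to0$.
\end{lemma}

\begin{proof}
By \eqref{off} it suffices to consider $T_0$. For $0\le g\in C_0^\infty(\Omega)$, Theorem \ref{main} and Lemma \ref{ell} give $\langle g,T_0g\rangle\to0$. Such functions span a dense subspace, so $T_0\to0$ strongly by \eqref{psd}.

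For $\zeta\in C_0^\infty(\Omega)$, Dynkin's formula gives $G_\eps[\nabla^2\zeta(v,v)]=-\zeta-\eps v\cdot\nabla\zeta$. Apply $\Pi$ and use \eqref{off}. By density we obtain
\begin{equation}\label{H2}
\|T_0\Delta\zeta\|\lesssim\eps\|\zeta\|_{H^2},\qquad\zeta\in H^2_0(\Omega).
\end{equation}
Fix $\eta>0$ and let $E=\{\delta\le2\eta\}$. For $g\in L^2(\Omega)$ put $g'=g1_{\Omega\setminus E}$, and decompose
\[
g=g1_E+(g'-g'*\varrho_\eta)+g'*\varrho_\eta .
\]
The map $g\mapsto g'*\varrho_\eta$ is compact, so its composition with $T_0$ tends to zero in norm. Since $\varrho_\eta$ is radial, Newton's theorem shows that the middle term is $\Delta\zeta$ for some $\zeta$ with compact support in $\Omega$ and $\|\zeta\|_{H^2}\lesssim\|g\|$. So \eqref{H2} applies to it.

For the first term, \eqref{dens} and the Markov property give $G_\eps1_E\le t+C|E|t^{-n/2}$ for every $t\ge\eps^2$. The same bound holds for $G_01_E$. By Schur's test,
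\[
\limsup_{\eps\to0}\|T_0\|^2\lesssim t+|E|t^{-n/2}\qquad\text{for every }t>0.
\]
Let $\eta\to0$, so that $|E|\to0$, and then let $t\to0$.
\end{proof}

The operator $G_0\Pi$ is compact, self-adjoint and non-negative. Its largest eigenvalue $\Lambda_0=1/\lambda_0$ is simple, with eigenvector $\phi$. By Lemma \ref{norm}, for small $\eps$ the operator $G_\eps$ has a simple real eigenvalue $\Lambda_\eps\to\Lambda_0$. The rest of its spectrum lies in a fixed disk of radius smaller than $\Lambda_0$, and the spectral projections converge in norm. Hence $\Lambda_\eps^{-j}\langle1,G_\eps^j1\rangle$ has a positive limit as $j\to\infty$. Since
\[
\int\E_z\tau^j\dm=j!\,\langle1,G_\eps^j1\rangle,
\]
we conclude that $\lambda_\eps=1/\Lambda_\eps$.

Write the eigenvector as $\phi+\chi$ with $\chi\perp\phi$. Project the eigenvalue equation onto $\phi^\perp$ and onto $\phi$. By the spectral gap, this gives
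\[
\|\chi\|\lesssim\|T\phi\|,\qquad\Lambda_\eps-\Lambda_0=\langle\phi,T\phi\rangle+\langle T^*\phi,\chi\rangle .
\]
The function $f=\phi$ satisfies \eqref{ass}, by \eqref{riesz} applied to $\phi=G_0(\lambda_0\phi)$. For this choice $\langle\phi,T\phi\rangle=\Er$. Since $T^*=JTJ$, the estimates \eqref{off} and \eqref{psd} give
\[
\|T^*\phi\|^2=\|T\phi\|^2\le\|T_0\|\,\Er+C\eps^2=o(\Er),
\]
where we used Theorem \ref{main} and $\eps^2=o(\Sq)$. Therefore
\[
\lambda_0-\lambda_\eps=(1+o(1))\,\lambda_0^2\,\Er ,
\]
and Theorem \ref{rate} follows from Theorem \ref{main}.

\section{Applications to rough boundaries: Theorems \ref{first}, \ref{plane} and \ref{Lq}}\label{sapp}

When $\partial\Omega$ is Ahlfors regular we put
\[
k^{(r)}(\xi):=\frac{\mu(B(\xi,r))}{\sigma(B(\xi,r))},
\]
and we let $\mathcal M$ denote the Hardy--Littlewood maximal operator of $\sigma$.

\subsection{Proof of Theorem \ref{first}}
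A covering argument and Theorem \ref{main} give
\[
\Er/\eps\approx\Sq/\eps\approx\int(k^{(\eps)})^2\,d\sigma .
\]
If $d\mu=k\,d\sigma$ with $k\in L^2(\sigma)$, then $k^{(\eps)}\to k$ in $L^2(\sigma)$, by Lebesgue's differentiation theorem and the bound $k^{(\eps)}\le\mathcal Mk$.

Conversely, Fubini's theorem gives $\int g\,d\mu\lesssim\liminf_{\eps\to0}\int g\,k^{(\eps)}d\sigma$ for continuous $g\ge0$. If $k^{(\eps)}$ is bounded in $L^2(\sigma)$ along a sequence, then $\int g\,d\mu\lesssim\|g\|_{L^2(\sigma)}$. So $\mu$ has a density in $L^2(\sigma)$. This proves the dichotomy.

In a bounded Lipschitz domain, Dahlberg's theorem \cite{D} bounds the non-tangential maximal function of the harmonic extension $H_g$ of $g$ in $L^2(\sigma)$ by $C\|g\|_{L^2(\sigma)}$. Hence
\[
\Big|\int g\,d\mu\Big|=\Big|\int_\Omega fH_g\,dx\Big|\lesssim\|g\|_{L^2(\sigma)},
\]
and the first alternative holds. The statement about $\lambda_\eps$ follows from Theorem \ref{rate}.

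\subsection{Proof of Theorem \ref{plane}}
For fixed $R>0$, a covering argument gives $\mathcal S_{R\eps}\approx\Sq$. By Lemma \ref{ell} and Theorem \ref{main}, $\Er\approx I(R\eps)$ for every fixed $R>0$ and all small $\eps$.

The function $w\circ\Phi$ is positive and harmonic near $\partial\mathbb D$, and it tends to zero there. By reflection and Hopf's lemma, $|\nabla(w\circ\Phi)|\approx1$ near $\partial\mathbb D$. The conformal invariance of the Dirichlet integral then gives $I(r)\approx|\{z:\delta(\Phi(z))<r\}|$ for small $r$. By Koebe's theorem, $\delta(\Phi(z))\approx(1-|z|)|\Phi'(z)|$. This proves the first assertion.

It follows that $s_*$ is the supremum of those $s>0$ for which
\[
\int_{\mathbb D}(1-|z|)^{-s}|\Phi'(z)|^{-s}\,dA(z)<\infty .
\]
The integral converges if $\beta_\Phi(-s)<1-s$. If it converges, then $\beta_\Phi(-s)\le1-s$, because the circular means of $|\Phi'|^{-s}$ increase with the radius.

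The function $s\mapsto\beta_\Phi(-s)$ is finite, convex and non-negative, and it vanishes at $0$. So it is continuous and non-decreasing on $[0,\infty)$. The equation $\beta_\Phi(-s)=1-s$ therefore has exactly one root, which lies in $(0,1]$ and equals $s_*$. The root is $1$ exactly when $\beta_\Phi(-1)=0$. Finally, convexity gives $1-s_*\le s_*\beta_\Phi(-1)$.

\subsection{Proof of Theorem \ref{Lq}}
By \eqref{small} and Ahlfors regularity, $d\mu_\eps=k_\eps\,d\sigma$ with
\[
k_\eps\lesssim k^{(\eps)}\le\mathcal Mk .
\]
By \eqref{large}, $k^{(C\eps)}\lesssim\mathcal Mk_\eps$. The maximal theorem and Fatou's lemma give
\[
\limsup_{\eps\to0}\|k_\eps\|_{L^q(\sigma)}\lesssim\|k\|_{L^q(\sigma)}\lesssim\liminf_{\eps\to0}\|k_\eps\|_{L^q(\sigma)} .
\]
Now assume the reverse H\"older inequality for $k$, and let $B=B(\xi,r)$ with $r\ge C\eps$. On $B$ we have $k_\eps\lesssim\mathcal M(k1_{2B})$. Using doubling and \eqref{large}, we conclude that
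\[
\Big(\frac1{\sigma(B)}\int_Bk_\eps^q\,d\sigma\Big)^{1/q}\lesssim\Big(\frac1{\sigma(2B)}\int_{2B}k^q\,d\sigma\Big)^{1/q}\lesssim\frac{\mu(2B)}{\sigma(2B)}\lesssim\frac{\mu_\eps(B)}{\sigma(B)} .
\]
This proves Theorem \ref{Lq}.

\end{document}
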